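\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbf H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[Vorticity and geometric continuation criteria]{The Beale-Kato-Majda criterion and geometric continuation for the incompressible free boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
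We prove a Beale-Kato-Majda theorem for the free boundary incompressible Euler equations without surface tension, on bounded domains in any dimension $d\geq2$. An $H^s$ solution, $s>\frac d2+1$, continues as long as the Taylor sign condition holds uniformly, the free surface is uniformly embedded and lies in $L^\infty_TC^{1,\epsilon}\cap L^1_TC^{1,\frac12}$, and the vorticity lies in $L^1_TL^\infty$. This strengthens the criterion of Ifrim, Pineau, Tataru and Taylor in three ways: (i) The Lipschitz norm of the velocity is replaced by the uniform norm of the vorticity, with no compensating boundary term, which answers a question of those authors; (ii) Their uniform H\"older bound on the velocity is no longer assumed; (iii) For irrotational flows the Taylor sign hypothesis is also removed, so that breakdown is decided by the shape of the surface alone.
\end{abstract}

\maketitle
\tableofcontents

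\section{Introduction}

We consider a droplet of ideal fluid filling a bounded connected domain $\Omega_t\subseteq\R^d$, $d\geq2$, of arbitrary topology. We write $\Gamma_t$ for its boundary and $n$ for the outward unit normal. With $D_t:=\partial_t+v\cdot\nabla$, the velocity $v$ and the pressure $p$ solve the \emph{free boundary Euler equations}
\begin{equation}\label{Euler}
\begin{cases}
D_tv=-\nabla p-ge_d,\quad \nabla\cdot v=0&\text{in }\Omega_t,\\
p=0&\text{on }\Gamma_t,\\
D_t\text{ is tangent to }\bigcup_t\{t\}\times\Gamma_t.
\end{cases}
\end{equation}
We pass to a freely falling frame and take $g=0$. The volume, the momentum and $\|v\|_{L^2(\Omega_t)}$ are then conserved. The pressure is determined by $\Delta p=-\tr(\nabla v)^2$. The \emph{vorticity} and the \emph{Taylor coefficient} are
\[
\omega_{ij}=(\curl v)_{ij}:=\partial_iv_j-\partial_jv_i,\qquad a:=-n\cdot\nabla p|_{\Gamma_t}.
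\]

In the whole space, Beale, Kato and Majda \cite{BKM} showed that a regular solution can break down at time $T$ only if $\int_0^T\|\omega\|_{L^\infty}dt=\infty$. We show that the same is true for \eqref{Euler}, unless the shape of the surface or the Taylor coefficient degenerates.

\subsection{The Cauchy problem and its control parameters}
We work in the framework of Ifrim, Pineau, Tataru and Taylor \cite{IPTT}. Their state space $\bH^s$ consists of pairs $(v,\Gamma)$ with $\Gamma\in H^s$, with $v\in H^s(\Omega)$ divergence free, and with $a>0$ on $\Gamma$. The size of a state is given by $\|(v,\Gamma)\|_{\bH^s}^2=\|v\|_{H^s(\Omega)}^2+\|\Gamma\|_{H^s}^2$. Here $\Gamma$ is measured as a graph over a smooth reference surface, within a small $C^{1,\epsilon}$ neighborhood of that surface called a \emph{collar}. They prove that \eqref{Euler} is locally well-posed in $\bH^s$ for $s>\frac d2+1$.

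From now on, a \emph{solution} means a solution in $C([0,T);\bH^s)$ with $s>\frac d2+1$ and $T<\infty$. The following definition combines the uniform thickness condition of \cite{IPTT} with their bound $\Gamma\in L^\infty_TC^{1,\epsilon}$.

\begin{definition}\label{d:unif}
The surfaces $\Gamma_t$ are \emph{uniformly $C^{1,\epsilon}$} if there are $R_0,L>0$ with the following property. For all $t<T$ and $x\in\Gamma_t$, in suitable orthonormal coordinates, $\Omega_t\cap B(x,R_0)$ is the part of the ball above the graph of a function with $C^{1,\epsilon}$ norm at most $L$. For such surfaces we set $\|\Gamma\|_{C^{1,\beta}}:=\|n\|_{C^\beta(\Gamma)}\geq1$.
\end{definition}

The result that we improve is the following.

\begin{theorem}[{\cite[Theorem 1.7]{IPTT}}]\label{t:old}
A solution continues past $T$ if $a\geq c_0>0$, the surfaces are uniformly $C^{1,\epsilon}$, and
\[
\sup_{t<T}\|v\|_{C^{\frac12+\epsilon}(\Omega_t)}+\int_0^T\|v\|_{W^{1,\infty}(\Omega_t)}+\|\Gamma_t\|_{C^{1,\frac12}}\,dt<\infty.
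\]
\end{theorem}

The homogeneous part of the time integral is invariant under the scaling $(t,x)\mapsto(\lambda^{1/2}t,\lambda x)$, which preserves $a$. In \cite[Section 1.3.4]{IPTT} the authors ask whether $\|v\|_{W^{1,\infty}}$ can be replaced by $\|\omega\|_{L^\infty}$. They point out that the vorticity does not determine the velocity without a boundary condition, and suggest that one may have to add a bound for $D_ta$.

\subsection{Historical comments}
The theorem of \cite{BKM} was extended to fixed bounded domains by Ferrari \cite{F}. For water waves, Craig and Wayne \cite{CW} asked which H\"older norms of the surface and of the velocity potential govern breakdown. Criteria for irrotational flows were found by Wang and Zhang \cite{WZ} and de Poyferr\'e \cite{dP}, and in two dimensions by Hunter, Ifrim and Tataru \cite{HIT}, Wu \cite{Wu}, and Ai, Ifrim and Tataru \cite{AIT}. The last two works allow rougher surfaces than we do, and our results do not contain theirs. The same applies to the recent small data theory of Ifrim, Pineau and Tataru \cite{IPT} in infinite depth.

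For flows with vorticity, Theorem~\ref{t:old} was preceded by the estimates of Christodoulou and Lindblad \cite{CL} and by the criterion of Wang, Zhang, Zhao and Zheng \cite{WZZZ}. Both use the curvature and the Lipschitz norm of $v$. The closest vorticity criterion is due to Ginsberg \cite{G}, for $d=3$ and $s>3$. Besides the Taylor sign condition and a lower bound for the injectivity radius, it requires bounded curvature and
\[
\int_0^T\big(\|\omega\|_{L^\infty(\Omega_t)}+\|\nabla v\|_{L^\infty(\Gamma_t)}+\|\mathcal Nv\|_{L^\infty(\Gamma_t)}\big)^2+\|n\cdot\nabla D_tp\|_{L^\infty(\Gamma_t)}\,dt<\infty,
\]
where $\mathcal N$ is the Dirichlet-to-Neumann operator. With surface tension, vorticity criteria were proved by Luo and Zhou \cite{LZ} and by Hao, Luo and Yang \cite{HLY}. These assume bounds for several derivatives of the normal velocity. As far as we know, every earlier criterion places a hypothesis on the velocity at the free surface.

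\subsection{An overview of the main results}
Our main result, Theorem~\ref{t:main} below, says that no such hypothesis is needed. It rests on two estimates, which we state first. Since Definition~\ref{d:unif} becomes weaker as $\epsilon$ decreases, we always assume that
\[
0<\epsilon<\min\{\tfrac18,\ s-\tfrac d2-1\},\qquad\text{and we set}\quad\gamma:=1+\epsilon.
\]
We measure a function $f\in C(\overline\Omega)$ at the length scale $r\in(0,1]$ by the $K$-functional
\[
K(r,f):=\inf_{h\in C^\gamma(\overline\Omega)}\|f-h\|_{L^\infty(\Omega)}+r^\gamma\|h\|_{C^\gamma(\Omega)},\qquad
\|f\|_{B^1_{\infty,1}}:=\sum_{k\geq0}2^kK(2^{-k},f).
\]

\subsubsection{Pointwise bounds for the velocity}
At a fixed time, the surface and the vorticity do not control the velocity. Over a time interval they do.

\begin{theorem}[Velocity bounds]\label{t:vel}
Consider a solution with uniformly $C^{1,\epsilon}$ surfaces and with $\omega\in L^1_TL^\infty$.
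\begin{enumerate}[label=(\roman*)]
\item We have $\sup_{t<T}\|v\|_{C^{\frac12+\epsilon}(\Omega_t)}<\infty$.
\item If in addition $\Gamma\in L^1_TC^{1,\frac12}$, then
\begin{equation}\label{CL}
\lim_{t_0\to T}\ \sup_{0<r\leq1}\ \frac1r\int_{t_0}^TK(r,v(t))\,dt=0.
\end{equation}
\end{enumerate}
\end{theorem}

The mechanism is that of Landau's inequality $\|f'\|^2\lesssim\|f\|\|f''\|$. The surface constrains the positions of the boundary particles, and the pressure controls their accelerations. If the normal velocity were too rough at scale $r$, it would wrinkle the surface within a time of order $r^{1/2}$.

\subsubsection{Energy estimates}
The bound \eqref{CL} misses the Lipschitz norm by a logarithm. The energy estimates of \cite{IPTT} have a growth rate containing $\|v\|_{W^{1,\infty}}\log(1+\|(v,\Gamma)\|_{\bH^s})$. Together these would give a squared logarithm, which does not rule out blowup. We therefore prove a different energy estimate, valid for all real $s>\frac d2+1$. Set
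\[
M(t):=1+\|(v,\Gamma)(t)\|_{\bH^s},\qquad B_1(t):=\|v\|_{B^1_{\infty,1}(\Omega_t)}+\|\Gamma_t\|_{C^{1,\frac12}}.
\]

\begin{theorem}[Energy estimates]\label{t:en}
Consider a solution with uniformly $C^{1,\epsilon}$ surfaces, $a\geq c_0>0$ and $v\in L^\infty_TC^{\frac12+\epsilon}$. There are $T_0<T$ and $C>0$ such that the surfaces $\Gamma_t$, $t\geq T_0$, lie in one collar, and
\[
M(t_1)\leq CM(t_0)\exp\Big(C\int_{t_0}^{t_1}B_1\,dt\Big),\qquad T_0\leq t_0\leq t_1<T.
\]
\end{theorem}

\subsubsection{The continuation criterion}

\begin{theorem}[Continuation criterion]\label{t:main}
Let $d\geq2$, $s>\frac d2+1$ and $T<\infty$. A solution $(v,\Gamma)\in C([0,T);\bH^s)$ of \eqref{Euler} continues in $\bH^s$ past $T$ if and only if the following conditions hold:
\begin{enumerate}[label=\alph*)]
\item (Taylor sign). There is $c_0>0$ such that $a\geq c_0$ on $[0,T)$.
\item (Uniform geometry). The surfaces are uniformly $C^{1,\epsilon}$ for some $\epsilon>0$.
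\item (Beale-Kato-Majda bound).
\[
\int_0^T\|\omega\|_{L^\infty(\Omega_t)}+\|\Gamma_t\|_{C^{1,\frac12}}\,dt<\infty.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Geometric continuation]\label{c:geo}
Consider a solution whose surfaces are uniformly $C^{1,\epsilon}$ and lie in $L^1_TC^{1,\frac12}$.
\begin{enumerate}[label=(\roman*)]
\item If the flow is irrotational, then it continues past $T$.
\item If $d=2$ and $a\geq c_0>0$, then it continues past $T$, whatever its vorticity.
\end{enumerate}
\end{corollary}

For droplets, the question of Craig and Wayne thus has an answer which does not involve the velocity potential.

\begin{remark}
The splash solutions of \cite{CCFGG,CS2} show that a condition excluding self-intersection is needed. As in Theorem~\ref{t:old}, condition b) lies $\epsilon$ derivatives above scaling. We have not decided whether a uniform Lipschitz bound would suffice, and there is a heuristic reason to doubt it. A corner forming self-similarly at the length scale $(T-t)^\mu$, $\mu<2$, would be uniformly Lipschitz and would lie in $L^1_TC^{1,\frac12}$. Numerical evidence for self-similar corner formation is given in \cite{LP}.
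\end{remark}

\subsection{Outline of the paper}
Section~\ref{s:prelim} collects pointwise elliptic estimates. Sections~\ref{s:vel} and \ref{s:en} prove Theorems~\ref{t:vel} and \ref{t:en}, independently of each other. Section~\ref{s:cont} combines them. From \cite{IPTT} we use Theorem~\ref{t:old} and several fixed time estimates, each stated where it is needed.

\section{Pointwise elliptic estimates}\label{s:prelim}

In this section and the next, $\Omega$ is one of the domains of a uniformly $C^{1,\epsilon}$ family. These domains are connected and have a fixed volume, so their diameters are bounded. Implicit constants depend only on $d,\epsilon,R_0,L,T$ and the volume. It is essential that they do not depend on $v$.

\subsection{Geometry and function spaces}
Throughout, we let
\[
\beta\in\{\epsilon,\tfrac12\},\qquad\alpha:=\beta+\tfrac12,\qquad\text{so that}\quad\gamma-\alpha\geq\epsilon.
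\]
For $x,y\in\Gamma$ we have
\begin{equation}\label{flat}
|n(x)\cdot(y-x)|\lesssim\|\Gamma\|_{C^{1,\beta}}|y-x|^{1+\beta}.
\end{equation}
We fix a sufficiently small dyadic number $r_0\leq T^2/4$, depending only on the above parameters. For $x\in\Gamma$ and $r\leq r_0$, the projection of $\Gamma\cap B(x,r)$ to the tangent plane at $x$ then covers the disc of radius $r/2$ about $x$, and $B(x-rn(x),r/2)\subseteq\Omega$.

Let $\cE$ be Stein's extension operator followed by a cutoff to a ball of bounded radius. It is uniformly bounded on $H^\sigma$ for $\sigma\geq0$ and on $C^\theta$ for $0\leq\theta\leq\gamma$; see \cite[Proposition 5.1]{IPTT}. Let $P_k$, $k\geq0$, be the inhomogeneous Littlewood-Paley projections. If $F$ is any extension of $f$, then Bernstein's inequalities give
\begin{equation}\label{KLP}
\|P_k\cE f\|_{L^\infty}\lesssim K(2^{-k},f),\qquad K(r,f)\lesssim\sum_k\min\{1,(2^kr)^\gamma\}\|P_kF\|_{L^\infty}.
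\end{equation}
In particular, $\|f\|_{C^\theta}\approx\sup_rr^{-\theta}K(r,f)$ for $0<\theta<1$, and $\|f\|_{C^1}\lesssim\|f\|_{B^1_{\infty,1}}$.

\subsection{The Dirichlet problem}
If $\Delta u=\nabla\cdot F+h$ in $\Omega$ and $u|_\Gamma=0$, then
\begin{equation}\label{Schauder}
\|u\|_{C^{1+\beta}}\lesssim\|\Gamma\|_{C^{1,\beta}}\big(\|F\|_{C^\epsilon}+\|h\|_{L^\infty}\big)+\|F\|_{C^\beta}.
\end{equation}
For $\beta=\epsilon$ this is the Schauder estimate of \cite[Section 8.11]{GT}. The case $\beta=\frac12$ follows by applying the local Schauder estimates on balls of radius $r_0\|\Gamma\|_{C^{1,1/2}}^{-2}$; see also \cite[Proposition 5.15]{IPTT}.

Let $\cH f$ be the harmonic extension of $f|_\Gamma$. The operator $\cH$ is bounded on $C(\overline\Omega)$ by the maximum principle, and on $C^\gamma$ by \eqref{Schauder}. Hence $K(r,\cH f)\lesssim K(r,f)$.

Now let $F\in L^\infty(\R^d)$ be supported in a ball of bounded radius, and let $\Delta u=\nabla\cdot F$ in $\Omega$ with $u|_\Gamma=0$. Then $u=(1-\cH)U$, where $U$ is the Newtonian potential of $\nabla\cdot F$. By \eqref{KLP},
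\begin{equation}\label{KDir}
K(r,u)\lesssim\sum_k\min\{1,(2^kr)^\gamma\}\,2^{-k}\|P_kF\|_{L^\infty}.
\end{equation}
The support condition is used here to bound $P_0U$ by a weak norm of $F$.

\subsection{The pressure}
As in \cite[Lemmas 7.5 and 7.9]{IPTT}, we write source terms in divergence form with the highest frequency undifferentiated. For $m=2,3$, consider the symmetric multilinear forms
\[
Q_m(V^1,\dots,V^m):=\sum_{\pi\in S_m}\operatorname{sgn}(\pi)\,\partial_{i_{\pi(1)}}V^1_{i_1}\cdots\partial_{i_{\pi(m)}}V^m_{i_m}.
\]
By antisymmetry, the derivative on $V^1$ can be pulled in front of the whole product, whether or not the fields are divergence free. With $V=\cE v$, we have $Q_2(V,V)=-\tr(\nabla v)^2$ and $Q_3(V,V,V)=2\tr(\nabla v)^3$ in $\Omega$. Telescoping along the sequence $P_{\leq k}V$ gives $Q_m(V,\dots,V)=\nabla\cdot\sum_kF_{m,k}$, where $F_{m,k}$ has frequencies $\lesssim2^k$ and
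\begin{equation}\label{null}
\|F_{m,k}\|_{L^\infty}\lesssim\|P_kV\|_{L^\infty}\Big(\sum_{l\leq k}2^l\|P_lV\|_{L^\infty}\Big)^{m-1}.
\end{equation}

\begin{lemma}\label{l:p}
If $N\geq\|v\|_{C^{(1+\epsilon)/2}}$, then
\begin{equation}\label{defG}
\|p\|_{C^{1+\beta}}\lesssim NG,\qquad\text{where}\quad G:=N\|\Gamma\|_{C^{1,\beta}}+\|v\|_{C^{\alpha-\epsilon/2}}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{null}, $\|F_{2,k}\|_{L^\infty}\lesssim2^{-k\beta}N\|v\|_{C^{\alpha-\epsilon/2}}$. Hence $F=\sum_kF_{2,k}$ satisfies $\|F\|_{C^\beta}\lesssim N\|v\|_{C^{\alpha-\epsilon/2}}$. For $\beta=\epsilon$ this gives $\|F\|_{C^\epsilon}\lesssim N^2$. Now apply \eqref{Schauder}.
\end{proof}

\section{Pointwise bounds for the velocity}\label{s:vel}

The aim of this section is to prove Theorem~\ref{t:vel}. The role of the missing boundary condition is played by the \emph{normal excess}
\[
\ex(r):=\sup_{x\in\Gamma}\ \inf_\ell\ \sup_{y\in\Gamma\cap B(x,r)}|n(x)\cdot v(y)-\ell(y)|,
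\]
where $\ell$ ranges over affine functions with $n(x)\cdot\nabla\ell=0$. The vorticity is measured by
\[
W_\alpha:=\sup_{k\geq0}2^{-k(1-\alpha)}\|P_k(1_\Omega\omega)\|_{L^\infty(\R^d)}\lesssim\|\omega\|_{L^\infty}.
\]
We first estimate these two quantities using the dynamics. We then show that they control $v$ at a fixed time.

\subsection{The normal excess}
Let $t_1\in(T/2,T)$ and $N\geq1+\sup_{[0,t_1]}\|v\|_{C^{(1+\epsilon)/2}}$. Define $G(t)$ by \eqref{defG}.

\begin{proposition}\label{p:ex}
Let $t\in[T/2,t_1]$, $r\leq r_0$ and $\tau:=r^{1/2}/N$. Then at time $t$,
\[
\ex(r)\lesssim r^\alpha G_r(t),\qquad\text{where}\quad G_r(t):=G(t)+G(t-\tau)+\frac1\tau\int_{t-\tau}^tG(t')\,dt'.
\]
\end{proposition}

\begin{proof}
Note that $\tau\leq T/2$. Fix $x\in\Gamma_t$, and let $y\in\Gamma_t\cap B(x,r)$. The particle trajectories $X_x,X_y$ through these points at time $t$ stay on the free surface. Put $Z=X_y-X_x$. As long as $|Z|\leq1$ we have $|\dot Z|\leq N|Z|^{(1+\epsilon)/2}\leq N|Z|^{1/2}$. By the choice of $\tau$, it follows that $|Z|\leq3r$ on $[t-\tau,t]$, and then
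\begin{equation}\label{Z1}
Z(t-\tau)=y-x+\cO(r^{1+\epsilon/2}).
\end{equation}
The Euler equations and Lemma~\ref{l:p} give $|\ddot Z|\lesssim NGr^\beta$. Since $N\tau r^\beta=r^\alpha$, Taylor's formula yields the finer expansion
\begin{equation}\label{Z2}
Z(t-\tau)=y-x-\tau\big(v(t,y)-v(t,x)\big)+\cO(\tau r^\alpha G_r(t)).
\end{equation}

Let $n'$ be the normal to $\Gamma_{t-\tau}$ at $X_x(t-\tau)$; it does not depend on $y$. Let $\Pi$ be the orthogonal projection onto $n(x)^\perp$. Applying \eqref{flat} at both times, we get
\begin{equation}\label{Z3}
|n'\cdot Z(t-\tau)|+|(1-\Pi)(y-x)|\lesssim r^{1+\beta}\big(\|\Gamma_t\|_{C^{1,\beta}}+\|\Gamma_{t-\tau}\|_{C^{1,\beta}}\big)\leq\tau r^\alpha G_r(t).
\end{equation}
Taking the inner product of \eqref{Z2} with $n'$ therefore gives
\begin{equation}\label{Z4}
n'\cdot\big(v(t,y)-v(t,x)\big)=\tau^{-1}n'\cdot\Pi(y-x)+\cO(r^\alpha G_r(t)).
\end{equation}

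It remains to replace $n'$ by $n(x)$. From \eqref{Z1} and the first inequality in \eqref{Z3} with $\beta=\epsilon$, we have $|n'\cdot\Pi(y-x)|\lesssim r^{1+\epsilon/2}$. The vectors $\Pi(y-x)$ fill a disc of radius $r/2$, so $|\Pi n'|\lesssim r^{\epsilon/2}$. Consequently $|n'\cdot n(x)|\geq\frac12$, and
\[
\big|\Pi n'\cdot\big(v(t,y)-v(t,x)\big)\big|\lesssim r^\alpha\|v(t)\|_{C^{\alpha-\epsilon/2}}\leq r^\alpha G(t).
\]
We subtract this term from \eqref{Z4} and divide by $n'\cdot n(x)$ to conclude.
\end{proof}

\subsection{Transport of the vorticity}
The point of the next estimate is that it is linear in the H\"older norm of $v$.

\begin{lemma}\label{l:vort}
For $\alpha=\frac12+\epsilon$ we have
\[
W_\alpha(t)\lesssim\|\omega(0)\|_{L^\infty}+\int_0^t\|\omega\|_{L^\infty}\|v\|_{C^\alpha}\,dt'.
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be the kernel of $P_k$, and put $F=P_k(1_\Omega\omega_{ij})$. This function is $C^1$ in $(t,x)$ and decays as $|x|\to\infty$. The vorticity equation reads $\partial_t\omega_{ij}=\partial_j(v_l\omega_{li})-\partial_i(v_l\omega_{lj})$. Hence $\partial_tF(t,x)=I[v]$, where
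\[
I[u]:=\int_{\Omega_t}\varphi(x-y)\big(\partial_j(u_l\omega_{li})-\partial_i(u_l\omega_{lj})\big)\,dy+\int_{\Gamma_t}\varphi(x-y)\,\omega_{ij}\,u\cdot n\,dS.
\]
For a constant vector $u$, the bracket equals $-u\cdot\nabla\omega_{ij}$, so $I[u]=-u\cdot\nabla F(t,x)$. This vanishes if $x$ is a maximum point of $|F(t)|$.

At such a point we therefore have $\partial_tF=I[v-v(\bar x)]$, where $\bar x$ is a point of $\overline\Omega_t$ closest to $x$. For $y\in\overline\Omega_t$ we have $|v(y)-v(\bar x)|\lesssim\|v\|_{C^\alpha}|x-y|^\alpha$. An integration by parts gives
\[
|\partial_tF|\lesssim\|\omega\|_{L^\infty}\|v\|_{C^\alpha}\Big(\int_{\R^d}|\nabla\varphi(y)||y|^\alpha dy+\int_{\Gamma_t}|\varphi(x-y)||x-y|^\alpha dS\Big).
\]
Both integrals are $\cO(2^{k(1-\alpha)})$. This bounds the derivative of the locally Lipschitz function $\|F(t)\|_{L^\infty}$ almost everywhere, and the lemma follows.
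\end{proof}

\subsection{A div-curl estimate at each scale}
At a fixed time, define the envelope
\begin{equation}\label{env}
c(r):=W_\alpha+\|v\|_{L^\infty}+\sum_{R\leq r_0}\min\Big\{\frac rR,\frac Rr\Big\}^{\epsilon/2}R^{-\alpha}\ex(R).
\end{equation}
Here and below, sums over $R$ are dyadic. We have $\ex(R)\leq R^\alpha c(R)$, and $c$ varies slowly: $c(R)\leq\max\{r/R,R/r\}^{\epsilon/2}c(r)$. Since $\gamma-\alpha\geq\epsilon$, it follows that
\begin{equation}\label{envsum}
\sum_R\min\{1,(r/R)^\gamma\}R^\alpha c(R)\lesssim r^\alpha c(r).
\end{equation}

\begin{proposition}\label{p:divcurl}
For $0<r\leq1$ we have $K(r,v)\lesssim r^\alpha c(r)$.
\end{proposition}

\begin{proof}
Write $v=u+w$ with $w=\cH v$.

\emph{Step 1: The contribution of the vorticity.} Since $\Delta u_j=\partial_i(1_\Omega\omega_{ij})$ in $\Omega$, the bound \eqref{KDir} gives $K(r,u)\lesssim r^\alpha W_\alpha$. It remains to estimate $w$.

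Suppose that $B(x,\sigma/2)\subseteq\Omega$ and $\sigma\leq1$. Let $\varphi_\sigma$ be a radial mollifier at scale $\sigma$ supported in $B(0,\sigma/4)$. Since $\curl w=\omega-\curl u$ is harmonic, at the point $x$ we have
\[
\nabla^2\curl w=\nabla^2\varphi_\sigma*(1_\Omega\omega)-\nabla^2\varphi_\sigma*\curl u.
\]
The first term is $\cO(\sigma^{\alpha-3}W_\alpha)$ by a Littlewood-Paley decomposition. The second has the form $\nabla^3\varphi_\sigma*u$. This kernel annihilates affine functions, so the term is $\cO(\sigma^{-3}K(\sigma,u))$. Thus
\begin{equation}\label{curlw}
|\nabla^2\curl w(x)|\lesssim\sigma^{\alpha-3}W_\alpha.
\end{equation}

\emph{Step 2: The normal component.} Fix $x_0\in\Gamma$. Put $\nu=n(x_0)$ and $x_\sigma=x_0-\sigma\nu$, where $\sigma\leq\sigma_0:=r_0/32$. We claim that the harmonic function $f=\nu\cdot w$ satisfies
\begin{equation}\label{D3f}
|\nabla^3f(x_\sigma)|\lesssim\sigma^{\alpha-3}c(\sigma).
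\end{equation}

Write $B_R=B(x_0,R)$, and let $\ell_R$ be an optimal affine function at $x_0$ in the definition of $\ex(R)$. The difference $\ell_R-\ell_{R/2}$ is $\cO(R^\alpha c(R))$ on $\Gamma\cap B_{R/2}$. It depends only on the tangential variables, so the same bound holds on all of $B_R$. Similarly, $|\ell_{r_0}|\lesssim\|v\|_{L^\infty}$ on $B_{r_0}$.

Take cutoffs $\chi_R$ supported in $B_R$ and equal to one on $B_{R/2}$, and set $f_R=\chi_R(f-\ell_R)$. Let $R_*\in[16\sigma,32\sigma)$ be dyadic. Then
\begin{equation}\label{fdec}
f=\cH f_{R_*}+\sum_{R_*<R\leq r_0}\cH(f_R-f_{R/2})+\cH(f-f_{r_0}).
\end{equation}
The first term is $\cO(\sigma^\alpha c(\sigma))$ by the maximum principle, so it satisfies \eqref{D3f} by interior estimates.

For a term in the sum, consider $h_R=\cH(f_R-f_{R/2})-(\ell_{R/2}-\ell_R)$. This harmonic function vanishes on $\Gamma\cap B_{R/4}$ and is $\cO(R^\alpha c(R))$ in $\Omega\cap B_{R/4}$. The local Schauder estimate at the boundary, rescaled, gives
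\[
[\nabla h_R]_{C^\epsilon(\Omega\cap B_{R/8})}\lesssim R^{\alpha-\gamma}c(R).
\]
Interior estimates on $B(x_\sigma,\sigma/2)$ then yield $|\nabla^3h_R(x_\sigma)|\lesssim\sigma^{-3}(\sigma/R)^\gamma R^\alpha c(R)$. The last term in \eqref{fdec} equals $\ell_{r_0}$ on $\Gamma\cap B_{r_0/2}$. By the same argument it contributes $\cO(\sigma^{\gamma-3}\|v\|_{L^\infty})$. Summing with \eqref{envsum} proves \eqref{D3f}.

\emph{Step 3: The remaining components.} Since $\nu$ is a constant vector,
\[
\nu\cdot\nabla w_j=\partial_jf+\nu_i(\curl w)_{ij}.
\]
By \eqref{curlw} and \eqref{D3f}, we get $|\frac d{d\sigma}\nabla^2w(x_\sigma)|\lesssim\sigma^{\alpha-3}c(\sigma)$. We integrate this from $\sigma_0$, using that $|\nabla^2w|\lesssim\|v\|_{L^\infty}$ at distance at least $\sigma_0/2$ from $\Gamma$. Every point of $\Omega$ at distance $\sigma\leq\sigma_0$ from $\Gamma$ has the form $x_\sigma$ for some $x_0$. Therefore
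\begin{equation}\label{D2w}
|\nabla^2w(x)|\lesssim\sigma^{\alpha-2}c(\sigma)\qquad\text{whenever }x\in\Omega,\ \dist(x,\Gamma)\gtrsim\sigma.
\end{equation}

\emph{Step 4: Return to the boundary.} This is the classical Hardy-Littlewood argument. Choose a partition of unity $\chi_i$ on $\overline\Omega$ and unit vectors $\nu_i$ such that, for $x\in\overline\Omega\cap\operatorname{supp}\chi_i$ and $0<R\leq2r_0$, the point $x+R\nu_i$ lies in $\Omega$ at distance $\gtrsim R$ from $\Gamma$. Define
\[
w^R(x):=\sum_i\chi_i(x)\big(2w(x+R\nu_i)-w(x+2R\nu_i)\big).
\]
Then $w^R\to w$ uniformly as $R\to0$, and $\|w^{r_0}\|_{C^2}\lesssim\|v\|_{L^\infty}$. The difference $w^{R/2}-w^R$ is built from finite differences which annihilate affine functions. By \eqref{D2w},
\[
\|\nabla^m(w^{R/2}-w^R)\|_{L^\infty}\lesssim R^{\alpha-m}c(R),\qquad m=0,1,2.
\]
Hence $K(r,w^{R/2}-w^R)\lesssim\min\{1,(r/R)^\gamma\}R^\alpha c(R)$, and \eqref{envsum} finishes the proof.
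\end{proof}

\subsection{Proof of Theorem~\ref{t:vel}}
For part (i) we take $\beta=\epsilon$. Given $t_1\in(T/2,T)$, let
\[
Y(t_1):=\sup_{[0,t_1]}\|v\|_{C^{\frac12+\epsilon}},\qquad N:=1+\sup_{[0,t_1]}\|v\|_{C^{(1+\epsilon)/2}}.
\]
In this case $G\lesssim N$. Propositions~\ref{p:ex} and \ref{p:divcurl} give $\|v(t)\|_{C^{\frac12+\epsilon}}\lesssim N+W_\alpha(t)$ on $[T/2,t_1]$. By Lemma~\ref{l:vort},
\[
Y(t_1)\lesssim Y(T/2)+N+\|\omega(0)\|_{L^\infty}+\int_0^{t_1}\|\omega\|_{L^\infty}Y\,dt.
\]
Interpolation and conservation of energy give $N\leq\mu Y(t_1)+C_\mu(1+\|v(0)\|_{L^2})$ for every $\mu>0$. The implicit constant above is independent of $N$, so we may absorb the term $\mu Y(t_1)$. Gr\"onwall's inequality then proves (i).

For part (ii) we take $\beta=\frac12$ and $\alpha=1$. By (i) we can fix one value of $N$ for all $t_1<T$. Put $\mathcal G=G+\|\omega\|_{L^\infty}$. Each function $G_R$ is a sum of backward translates of $G$ and of an average of such translates. Moreover, the weights in \eqref{env} are summable uniformly in $r$. Propositions~\ref{p:ex} and \ref{p:divcurl} therefore give, for every interval $I\subseteq[T/2,t_1]$,
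\begin{equation}\label{intK}
\sup_{0<r\leq1}\frac1r\int_IK(r,v)\,dt\lesssim\sup\Big\{\int_{I'}\mathcal G\,dt:\ I'\subseteq[0,t_1]\text{ an interval},\ |I'|=|I|\Big\}.
\end{equation}
All terms in $\mathcal G$ are integrable on $[0,T)$ by hypothesis, except possibly $\|v\|_{C^{1-\epsilon/2}}$. For this term and any $k_0$, we have
\[
\int_{T/2}^{t_1}\|v\|_{C^{1-\epsilon/2}}\,dt\lesssim\sum_k2^{k(1-\epsilon/2)}\int_{T/2}^{t_1}K(2^{-k},v)\,dt\lesssim2^{k_0}N+2^{-k_0\epsilon/2}\int_0^{t_1}\mathcal G\,dt.
\]
Here we used $K(r,v)\leq N$ for $k\leq k_0$ and \eqref{intK} for $k>k_0$. The last integral is finite since $t_1<T$, and for large $k_0$ it can be absorbed. Letting $t_1\to T$ shows that $\mathcal G\in L^1(0,T)$. Now \eqref{CL} follows from \eqref{intK} and the absolute continuity of the integral. \qed

\section{Higher energy bounds}\label{s:en}

In this section we prove Theorem~\ref{t:en}. Implicit constants may now depend on the uniform bounds in its hypotheses and on the finitely many charts chosen below, but not on time. In particular, $\|p\|_{C^\gamma}\lesssim1$ by Lemma~\ref{l:p}.

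Since $v$ is bounded, the surfaces move with bounded speed. By their uniform regularity they converge as $t\to T$, in $C^{1,\epsilon'}$ for every $\epsilon'<\epsilon$, to the boundary $\Gamma_T$ of a connected $C^{1,\epsilon}$ domain $\Omega_T$. As in \cite[Section 9.5]{IPTT}, they lie in one collar, with exponent $\epsilon/2$, for $t\geq T_0$. We may increase $T_0$ below. By Gr\"onwall's inequality, it suffices to prove the following.

\begin{proposition}\label{p:en}
There is an energy $E(t)=E(v(t),\Gamma_t)$ on $[T_0,T)$ with the following properties:
\begin{enumerate}[label=(\roman*)]
\item (Coercivity). $E\approx M^2$.
\item (Propagation). $E(t_1)-E(t_0)\lesssim\int_{t_0}^{t_1}B_1M^2\,dt$.
\end{enumerate}
\end{proposition}

We estimate tangential derivatives and the vorticity separately, in the tradition of \cite{CL,CS1,MR}. To work at the regularity of $B_1$, we flatten the boundary with a defining function whose material derivative is as regular as $v$.

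\subsection{Balanced Sobolev estimates}
We recall Corollary 5.4, Proposition 5.5 and Proposition 5.19 of \cite{IPTT}, the last two with trivial partitions. Let $\theta,\theta'\in[0,1]$. Uniformly in the collar,
\begin{align}
\|\partial f\,\partial h\|_{H^\sigma(\Omega)}&\lesssim\|f\|_{C^\theta}\|h\|_{H^{\sigma+2-\theta}}+\|h\|_{C^{\theta'}}\|f\|_{H^{\sigma+2-\theta'}},\label{prod}\\
\|F\circ\Theta\|_{H^\sigma(\R^m)}&\lesssim\|F\|_{H^\sigma}+\|\Theta-Id\|_{H^{\sigma+1-\theta}}\|F\|_{C^\theta},\label{Moser}\\
\|f\|_{H^\sigma(\Omega)}&\lesssim\|\Delta f\|_{H^{\sigma-2}(\Omega)}+\|f\|_{H^{\sigma-\frac12}(\Gamma)}+\big(1+\|\Gamma\|_{H^{\sigma+\frac12-\theta}}\big)\|f\|_{C^\theta}.\label{Dir}
\end{align}
These hold for $\sigma>0$, $\sigma\geq0$ and $\sigma\geq2$, respectively. In \eqref{Moser}, $\Theta$ is a diffeomorphism of $\R^m$ with $D\Theta$ and $D(\Theta^{-1})$ bounded in $C^\epsilon$.

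We apply \eqref{Moser} with $\theta=\epsilon$ to $D(\Theta^{-1})-I=((D\Theta)^{-1}-I)\circ\Theta^{-1}$. For $\sigma\geq1$ this bounds $\|\Theta^{-1}-Id\|_{H^\sigma}$ by a multiple of $\|\Theta-Id\|_{H^\sigma}+\|\Theta^{-1}-Id\|_{H^{\sigma-\epsilon}}$. By iteration,
\begin{equation}\label{inv}
\|\Theta^{-1}-Id\|_{H^\sigma}\lesssim\|\Theta-Id\|_{H^\sigma}.
\end{equation}

\subsection{Estimates for the defining function and the pressure}
Define $\rho$ by
\[
-\Delta\rho=1\ \text{ in }\Omega_t,\qquad\rho=0\ \text{ on }\Gamma_t.
\]
Then $\|\rho\|_{C^\gamma}\lesssim1$. When pulled back by the flow, the Dirichlet problems for $\rho$ and $p$ have divergence form coefficients in $C^1_tC^\epsilon$. Their source terms lie in $C^1_tL^q$ for some $q>d$, because $\nabla^2p\in H^{s-\frac32}$. Thus $\rho$, $p$ and their gradients are continuously differentiable along trajectories for $t<T$. This justifies the computations below.

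\begin{lemma}\label{l:ell}
We have
\begin{align}
\|p\|_{C^{\frac32}}+\|\rho\|_{C^{\frac32}}+\|D_t\rho\|_{C^1}+\|D_tp\|_{C^1}&\lesssim B_1,\label{ellB}\\
\|p\|_{H^{s+\frac12}}+\|\rho\|_{H^{s+\frac12}}+\|D_t\rho\|_{H^s}&\lesssim M,\label{ellM}
\end{align}
and $\|D_t\rho\|_{C^{1/2}}\lesssim1$.
\end{lemma}

\begin{proof}
The $C^{3/2}$ bounds follow from \eqref{Schauder} and Lemma~\ref{l:p}.

The function $\partial_t\rho$ is harmonic, and $D_t\rho$ vanishes on $\Gamma$. Hence $D_t\rho=\mathcal Lv$, where $\mathcal Lu:=(1-\cH)(u\cdot\nabla\rho)$. The operator $\mathcal L$ is bounded on $C(\overline\Omega)$. For any vector field $u\in C^\gamma$ we have
\begin{equation}\label{Lu}
\Delta\mathcal Lu=\partial_i\big((\partial_iu_j+\partial_ju_i)\partial_j\rho-(\nabla\cdot u)\partial_i\rho\big)-\nabla\cdot u,
\end{equation}
so by \eqref{Schauder} it is also bounded on $C^\gamma$. Therefore $K(r,D_t\rho)\lesssim K(r,v)$, which gives both pointwise bounds for $D_t\rho$.

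Next, $D_tp$ vanishes on $\Gamma$. Commuting $D_t$ with the pressure equation gives
\[
\Delta D_tp=\partial_j\big(3\partial_ip\,\partial_iv_j+\partial_ip\,\partial_jv_i\big)+2\tr(\nabla v)^3.
\]
We extend $p$ and $v$ by $\cE$. Multiplication by a $C^\epsilon$ function is bounded on $B^0_{\infty,1}(\R^d)$, so the bracket has $B^0_{\infty,1}$ norm $\lesssim\|v\|_{B^1_{\infty,1}}$. For the cubic term, \eqref{null} gives $\|F_{3,k}\|_{L^\infty}\lesssim2^{-2k\epsilon}\|v\|_{C^1}$, so $\sum_kF_{3,k}$ has $C^{2\epsilon}$ norm $\lesssim B_1$. After a cutoff, we have $\Delta D_tp=\nabla\cdot F$ in $\Omega$ with $\sum_k\|P_kF\|_{L^\infty}\lesssim B_1$. Then \eqref{KDir} yields $\|D_tp\|_{B^1_{\infty,1}}\lesssim B_1$.

We turn to \eqref{ellM}. By \eqref{prod}, $\|\Delta p\|_{H^{s-3/2}}\lesssim\|v\|_{C^{1/2}}\|v\|_{H^s}$. The bounds for $p$ and $\rho$ thus follow from \eqref{Dir} with $\sigma=s+\frac12$ and $\theta=1$. By \eqref{Lu} and \eqref{prod},
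\[
\|\Delta D_t\rho\|_{H^{s-2}}\lesssim\|\rho\|_{C^1}\|v\|_{H^s}+\|v\|_{C^{1/2}}\|\rho\|_{H^{s+\frac12}}\lesssim M.
\]
We conclude using \eqref{Dir} with $\sigma=s$ and $\theta=\frac12$.
\end{proof}

\subsection{Boundary coordinates}
We use Hopf's lemma in the following form; see \cite{AN}. If a positive superharmonic function on a $C^{1,\epsilon}$ domain is $C^1$ up to the boundary and vanishes there, then its gradient does not vanish on the boundary.

Fix $x_*\in\Gamma_T$. By Hopf's lemma there are orthonormal coordinates $(x',x_d)$ centered at $x_*$ in which $\nabla\rho(T,x_*)=\lambda e_d$ with $\lambda>0$. With a cutoff $\chi$ equal to one on the unit ball, set
\[
\Theta_t(x):=\big(x',\ x_d+\chi(x/r_*)(\lambda^{-1}\cE\rho(t,x)-x_d)\big).
\]
The functions $\cE\rho(t)$ are bounded in $C^\gamma$. By uniqueness for the Dirichlet problem, each of their $C^1$ limits as $t\to T$ agrees with $\rho(T)$ on $\overline\Omega_T$. So if $r_*$ is small and $T_0$ is close to $T$, then $\|D\Theta_t-I\|_{L^\infty}\leq\frac12$, and $\Theta_t$ is a diffeomorphism of $\R^d$.

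Write $y=(y',z)=\Theta_t(x)$, $\Theta_t^{-1}(y)=(y',\phi(t,y))$ and $\eta=\phi|_{z=0}$. A fixed half ball $Q=\{|y|<r_*/4,\ z\geq0\}$ corresponds to a part of $\overline\Omega_t$. There $z=\rho/\lambda$, and the free surface is $\{z=0\}=\{x_d=\eta\}$.

We use the same letter for a function $f$ on $\Omega_t$ and for $\cE f\circ\Theta_t^{-1}$. The symbols $\nabla$ and $\partial_i$ still denote Eulerian derivatives. In $Q$ we have
\[
\partial_i=\partial_{y_i}-\frac{\partial_{y_i}\phi}{\partial_z\phi}\partial_z\quad(i<d),\qquad\partial_d=\frac{\partial_z}{\partial_z\phi},\qquad D_t=\partial_t+U\cdot\nabla_y,
\]
where $U=(v',D_t\rho/\lambda)$. We abbreviate the first two formulas as $\nabla=A(\nabla_y\phi)\nabla_y$. In the $y$ coordinates, $v$, $U$, $\nabla_y\phi$ and $\nabla_yp$ are bounded, and $\partial_z\phi\approx1$. Moreover,
\begin{equation}\label{chart}
\begin{aligned}
\|(v,U)\|_{C^1}+\|(\nabla_y\phi,\nabla_yp)\|_{C^{1/2}}&\lesssim B_1,\\
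\|(v,U)\|_{H^s}+\|(\phi-z,p)\|_{H^{s+\frac12}}&\lesssim M.
\end{aligned}
\end{equation}
The first line follows from \eqref{ellB} and the chain rule. The second follows from \eqref{ellM}, \eqref{inv} and \eqref{Moser}, with $\theta=\frac12$ for $v$ and $U$ and with $\theta=1$ for $p$.

\subsection{Constructing the energy functional}
Fix an integer $m$ with $2m>s+2$. Choose $\kappa\in C_c^\infty(\R^{d-1})$ whose Fourier transform does not vanish on $\{|\xi|\leq2\}$. Let $\Lambda_j$ be convolution in $y'$ with $2^{j(d-1)}(\Delta^m\kappa)(2^jy')$. Let $\zeta(y)$ be a cutoff supported in $\{|y|<r_*/8\}$ and equal to one near the origin. We only use $j\geq j_0$, with $j_0$ so large that $\Lambda_jf$ on $Q\cap\operatorname{supp}\zeta$ depends only on $f|_Q$.

For a sequence of functions we write $\|f_j\|_\sigma^2:=\sum_{j\geq j_0}2^{2j\sigma}\|f_j\|_{L^2}^2$. By Plancherel's theorem, on $\R^{d-1}$,
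\begin{equation}\label{Plan}
\|\Lambda_jf\|_\sigma+\|f\|_{L^2}\approx\|f\|_{H^\sigma},\qquad0<\sigma\leq s+\tfrac12.
\end{equation}

\begin{lemma}\label{l:comm}
Let $\theta\in\{\frac12,1\}$ and $\sigma\in\{s-\frac12,s\}$, and let $F$ be smooth with $F(0)=0$. On $\R^{d-1}$ we have
\begin{align}
\|[\Lambda_j,f]h\|_\sigma&\lesssim\|f\|_{C^\theta}\|h\|_{H^{\sigma-\theta}}+\|f\|_{H^\sigma}\|h\|_{L^\infty},\label{c1}\\
\|[\Lambda_j,f]h-h\Lambda_jf\|_s&\lesssim\|f\|_{C^1}\|h\|_{H^{s-1}}+\|h\|_{C^{1/2}}\|f\|_{H^{s-\frac12}},\label{c2}\\
\|\Lambda_jF(h)-F'(h)\Lambda_jh\|_s&\lesssim_{\|h\|_{L^\infty}}(1+\|h\|_{C^{1/2}})\|h\|_{H^{s-\frac12}}.\label{c3}
\end{align}
\end{lemma}

\begin{proof}
Let $T_fh=\sum_kP_{<k-3}f\,P_kh$. The standard paraproduct and paralinearization estimates \cite[Section 2.8]{BCD} bound
\[
\|fh-T_fh\|_{H^\sigma},\qquad\|fh-T_fh-T_hf\|_{H^s},\qquad\|F(h)-T_{F'(h)}h\|_{H^s}
\]
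by the right-hand sides of \eqref{c1}, \eqref{c2} and \eqref{c3}, respectively. By \eqref{Plan}, it therefore suffices to show that
\[
\|\Lambda_jT_fh-f\Lambda_jh\|_\sigma\lesssim\|f\|_{C^\theta}\|h\|_{H^{\sigma-\theta}}.
\]
At a point $y'$, the function on the left equals $\sum_k\Lambda_j[(P_{<k-3}f-f(y'))P_kh](y')$. For $k\geq j$ the summand has $L^2$ norm $\lesssim2^{-j\theta}\|f\|_{C^\theta}\|P_kh\|_{L^2}$. For $k<j$ we move $\Delta^m$ off the kernel, and obtain the bound $2^{2m(k-j)}2^{-k\theta}\|f\|_{C^\theta}\|P_kh\|_{L^2}$. These bounds can be summed, since $\theta<\sigma<2m$.
\end{proof}

In the half space we apply this lemma for each $z$, and then integrate in $z$.

Cover $\Gamma_T$ by the interiors of finitely many of the regions $\{\zeta=1\}$. After increasing $T_0$, these regions also cover $\Gamma_t$ for $t\geq T_0$. In each chart we put
\[
w_j:=\Lambda_jv,\qquad q_j:=\Lambda_jp,\qquad\psi_j:=\Lambda_j\phi,\qquad b:=\partial_dp.
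\]
On the boundary, $b=a(1+|\nabla_{y'}\eta|^2)^{-1/2}\approx1$ by the Taylor sign condition. We define
\[
E_j:=\frac12\int_{\Omega_t}\zeta^2|w_j|^2\,dx+\frac12\int_{\{z=0\}}\zeta^2b\,\psi_j^2\,dy'.
\]
Write $s-1=l+\vartheta$ with $l$ an integer and $0\leq\vartheta<1$. Let $E_\omega:=\sum_{|\mu|\leq l}\|\partial^\mu\omega\|^2_{H^\vartheta(\Omega_t)}$, where for $\vartheta>0$ we use the intrinsic Gagliardo norm. The domains are uniformly Lipschitz, so $E_\omega\approx\|\omega\|_{H^{s-1}}^2$. The full energy is
\[
E:=1+E_\omega+\sum_{\text{charts}}\ \sum_{j\geq j_0}2^{2js}E_j.
\]

We write $f_j=\cO_\sigma(X)$ if $\|f_j\|_\sigma\lesssim X$, with $L^2$ norms taken on $Q\cap\operatorname{supp}\zeta$. We write $\cO_\sigma^\Gamma(X)$ for the same bound on $\{z=0\}\cap\operatorname{supp}\zeta$. By \eqref{chart}, \eqref{Plan} and the trace theorem,
\begin{equation}\label{sizes}
\begin{gathered}
w_j=\cO_s(M),\qquad q_j,\psi_j=\cO_{s+\frac12}(M),\qquad\nabla\psi_j=\cO_{s-\frac12}(M),\\
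w_j=\cO^\Gamma_{s-\frac12}(M),\qquad\psi_j=\cO^\Gamma_s(M).
\end{gathered}
\end{equation}

\subsection{Coercivity of the energy functional}
The bound $E\lesssim M^2$ follows from \eqref{sizes}. For the converse, we commute $\zeta$ with $\Lambda_j$ using \eqref{c1}, and then use \eqref{Plan} and interpolation. In the half space $z\geq0$ this gives
\[
\|\zeta\eta\|_{H^s}+\|\zeta v\|_{L^2_zH^s_{y'}}\lesssim E^{\frac12}+\|\eta\|_{H^{s-1}}+\|v\|_{H^{s-1}}\lesssim E^{\frac12}+M^{1-\frac1s}=:D.
\]
It follows that
\[
\|\zeta v|_{z=0}\|^2_{H^{s-\frac12}}\lesssim\|\zeta v\|_{L^2_zH^s_{y'}}\|\partial_z(\zeta v)\|_{L^2_zH^{s-1}_{y'}}\lesssim DM.
\]

The maps from our charts to the collar coordinates and to the graph coordinates of \cite{IPTT} are smooth functions of $(y',\eta(y'))$. Where $\zeta=1$, they are bounded in $C^\gamma$ and have $H^s$ norm $\lesssim D$. By \eqref{inv} and \eqref{Moser}, applied locally with $\theta=1$ for the surface and $\theta=\frac12$ for $v$, we get
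\[
\|\Gamma\|_{H^s}\lesssim D,\qquad\|v\|_{H^{s-\frac12}(\Gamma)}\lesssim D+(DM)^{\frac12}.
\]
Since $\Delta v_j=\partial_i\omega_{ij}$, the estimate \eqref{Dir} with $\sigma=s$ and $\theta=\frac12$ now gives $M\lesssim D+(DM)^{1/2}$. Hence $M\lesssim E^{1/2}+M^{1-1/s}$. As $E\geq1$, we conclude that $M^2\lesssim E$.

\subsection{Proof of energy propagation}
We begin with the vorticity. For $|\mu|\leq l$, the function $D_t\partial^\mu\omega$ is a sum of products $\partial^{\mu_1}\nabla v\,\partial^{\mu_2}\nabla v$ with $|\mu_1|+|\mu_2|=|\mu|$. Each has $H^\vartheta$ norm $\lesssim\|v\|_{C^1}\|v\|_{H^s}$. This follows after extension from the Gagliardo-Nirenberg inequality if $\vartheta=0$, and from the paraproduct decomposition otherwise. The flow preserves volume, and along the flow the logarithmic derivative of the Gagliardo kernel $|x-\tilde x|^{-d-2\vartheta}$ is $\cO(\|v\|_{C^1})$. Differentiating in Lagrangian variables, we obtain $\frac d{dt}E_\omega\lesssim B_1M^2$.

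The tangential variables solve an approximate linearized system.

\begin{lemma}\label{l:lin}
In each chart, $q_j=0$ on $\{z=0\}$ and
\begin{align}
D_tw_j+\nabla q_j-b\nabla\psi_j&=\cO_s(B_1M),\label{L1}\\
\nabla\cdot w_j&=\cO_{s-\frac12}(B_1M),\label{L2}\\
D_t\psi_j+w_j\cdot(\nabla_{y'}\eta,-1)&=\cO^\Gamma_s(B_1M).\label{L3}
\end{align}
\end{lemma}

\begin{proof}
The first claim holds because $\Lambda_j$ acts tangentially. For the others we use \eqref{chart} throughout.

Applying $\Lambda_j$ to the Euler equations gives
\[
D_tw_j+\Lambda_j\big(A(\nabla_y\phi)\nabla_yp\big)=-[\Lambda_j,U]\cdot\nabla_yv.
\]
The right-hand side is $\cO_s(B_1M)$ by \eqref{c1} with $\theta=1$. The linearization of $A(\nabla_y\phi)\nabla_yp$ in the direction $(\delta\phi,\delta p)$ is $\nabla\delta p-\partial_dp\,\nabla\delta\phi$. Thus \eqref{c3} with $h=(\nabla_y\phi-e_d,\nabla_yp)$ proves \eqref{L1}.

Incompressibility gives $\nabla\cdot w_j=-[\Lambda_j,A_{ik}-\delta_{ik}]\partial_{y_k}v_i$. So \eqref{L2} follows from \eqref{c1} with $\theta=\frac12$ and $\sigma=s-\frac12$.

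On $\{z=0\}$ we have $D_t=\partial_t+v'\cdot\nabla_{y'}$ and $D_t\eta=v_d$. We apply $\Lambda_j$ and use \eqref{c2} with $f=v'$ and $h=\nabla_{y'}\eta$. Since $\|v|_{z=0}\|_{H^{s-1/2}}+\|\eta\|_{H^s}\lesssim M$, this proves \eqref{L3}.
\end{proof}

Write $X_j\simeq Y_j$ if $\sum_j2^{2js}|X_j-Y_j|\lesssim B_1M^2$. By Cauchy-Schwarz, the integral of a product $\cO_\sigma(M)\,\cO_{2s-\sigma}(B_1M)$ is $\simeq0$, and likewise on the boundary. Since $D_t\zeta=\cO(1)$, equation \eqref{L1} gives
\[
\frac d{dt}\frac12\int_{\Omega_t}\zeta^2|w_j|^2dx\simeq-\int_{\Omega_t}\zeta^2w_j\cdot\nabla q_j\,dx+\int_{\Omega_t}\zeta^2b\,w_j\cdot\nabla\psi_j\,dx.
\]
The first term on the right equals $\int q_j\nabla\cdot(\zeta^2w_j)\,dx$, which is $\simeq0$ by \eqref{sizes} and \eqref{L2}.

In the second term $b$ is not differentiable, so we regularize it. Let $b_j=P_{\leq j}\partial_d\cE p$, in Eulerian coordinates. By \eqref{ellB},
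\[
|b_j|\lesssim1,\qquad|b-b_j|\lesssim2^{-j/2}B_1,\qquad|\nabla b_j|\lesssim2^{j/2}B_1.
\]
By \eqref{sizes} and \eqref{L2}, it follows that
\begin{gather*}
(b-b_j)\nabla\psi_j=\cO_s(B_1M),\qquad\nabla\cdot(\zeta^2b_jw_j)=\cO_{s-\frac12}(B_1M),\\
(b-b_j)w_j=\cO^\Gamma_s(B_1M).
\end{gather*}
These three bounds allow us to replace $b$ by $b_j$, to integrate by parts, and to restore $b$ on the boundary. Since $n\,dS=(\nabla_{y'}\eta,-1)\,dy'$, we arrive at
\begin{equation}\label{kin}
\frac d{dt}\frac12\int_{\Omega_t}\zeta^2|w_j|^2dx\simeq\int_{\{z=0\}}\zeta^2b\,\psi_j\,w_j\cdot(\nabla_{y'}\eta,-1)\,dy'.
\end{equation}

For the boundary energy we compute
\[
\frac d{dt}\frac12\int\zeta^2b\,\psi_j^2\,dy'=\int\zeta^2b\,\psi_jD_t\psi_j\,dy'+\frac12\int\big(D_t(\zeta^2b)+\zeta^2b\,\nabla_{y'}\cdot v'\big)\psi_j^2\,dy'.
\]
By \eqref{ellB}, $D_tb=\partial_dD_tp-\partial_dv\cdot\nabla p=\cO(B_1)$, so the last integral is $\simeq0$. By \eqref{L3}, the first integral cancels the right-hand side of \eqref{kin}, up to a term $\simeq0$. Thus $\frac d{dt}E_j\simeq0$. Each $E_j$ is continuously differentiable. Integrating in time and summing over $j$ and the charts completes the proof of Proposition~\ref{p:en}, and hence of Theorem~\ref{t:en}. \qed

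\section{Continuation of solutions}\label{s:cont}

We now combine the velocity bounds with the energy estimates. The norm in \eqref{CL} is of Chemin-Lerner type \cite{ChL}. That such a norm is enough for the logarithmic argument of \cite{BKM} was observed in the whole space by Planchon \cite{P}.

\subsection{Proof of Theorem~\ref{t:main}}
If the solution continues past $T$, then a), b) and c) follow from Sobolev embedding and the compactness of $[0,T]$.

Conversely, assume a), b) and c). By Theorem~\ref{t:vel}, we have $v\in L^\infty_TC^{\frac12+\epsilon}$ and
\[
\delta(t_0):=\sup_{k\geq0}\int_{t_0}^T2^kK(2^{-k},v)\,dt\longrightarrow0\qquad\text{as }t_0\to T.
\]
In particular, Theorem~\ref{t:en} applies. For $T_0\leq t_0<t_1<T$, let $S=2\sup_{[t_0,t_1]}M$. Since $H^s\subseteq C^\gamma$, we have $2^kK(2^{-k},v)\lesssim2^{-k\epsilon}S$ on $[t_0,t_1]$. Splitting the sum over $k$ at $\epsilon^{-1}\log_2S$ gives
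\[
\int_{t_0}^{t_1}\|v\|_{B^1_{\infty,1}}\,dt\lesssim1+\delta(t_0)\log S.
\]
By Theorem~\ref{t:en} and c), we conclude that
\[
S\leq C'M(t_0)\,S^{C'\delta(t_0)},
\]
with $C'$ independent of $t_0$ and $t_1$. Fix $t_0$ so that $C'\delta(t_0)\leq\frac12$. Then $S\leq(C'M(t_0))^2$ for all $t_1<T$. Hence $v$ is bounded in $H^s$, and so in $W^{1,\infty}$, up to time $T$. By Theorem~\ref{t:old}, the solution continues. \qed

\subsection{Proof of Corollary~\ref{c:geo}}
In two dimensions $\|\omega\|_{L^\infty}$ is conserved, so (ii) is immediate. For (i) we only need to verify condition a). That $a>0$ for irrotational flows is a classical consequence of Hopf's lemma; we show that the bound is uniform.

Theorem~\ref{t:vel}(i) does not require a lower bound for $a$. Together with Lemma~\ref{l:p}, it shows that $v$ is bounded in $C^{\frac12+\epsilon}$ and $p$ is bounded in $C^\gamma$. As in Section~\ref{s:en}, the domains converge to a connected $C^{1,\epsilon}$ domain $\Omega_T$. Let $\bar v$ be the mean of $v$. The quantity $\int_{\Omega_t}|v-\bar v|^2dx$ is conserved. It is positive, since a constant velocity would give $a=0$.

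Suppose that $a(t_k,x_k)\to0$ for some $t_k\to T$ and $x_k\in\Gamma_{t_k}$. Along a subsequence, $\cE v(t_k)\to v_T$ uniformly, $\cE p(t_k)\to p_T$ in $C^1$, and $x_k\to x\in\Gamma_T$. The velocities are harmonic, so they converge smoothly on compact subsets of $\Omega_T$. Their gradients are symmetric, and therefore
\[
-\Delta p_T=|\nabla v_T|^2\ \text{ in }\Omega_T,\qquad p_T=0\ \text{ on }\Gamma_T,\qquad\nabla p_T(x)=0.
\]
By the conservation law, $v_T$ is not constant on $\Omega_T$. Hence $p_T>0$ in $\Omega_T$, and $\nabla p_T(x)=0$ contradicts Hopf's lemma. Thus a) holds, and Theorem~\ref{t:main} applies. \qed

\end{document}
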